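\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,framed}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TH}{\mathcal{T}_H}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title{An Exponentially Convergent Finite Element Method for Eigenvalue Problems on Polytopes of Any Dimension and for Many-Electron Molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct conforming finite element spaces from a coarse simplicial mesh by one explicit refinement rule. For second order elliptic eigenvalue problems with piecewise analytic coefficients on an arbitrary Lipschitz polytope in $\R^d$, $d\ge2$, the error with $N$ unknowns is at most $C\exp(-bN^{1/(2d-1)})$. For the Schr\"odinger equation of an atom or molecule with $n$ electrons and exact Coulomb interaction, the error is at most $C\exp(-bN^{1/(9n-1)})$. In both cases every eigenvalue below the essential spectrum can be computed in time polynomial in the number of required digits. The proof uses a group of piecewise projective maps that preserves the coarse mesh. It yields anisotropic analytic estimates near faces and collision sets of all dimensions at once.
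\end{abstract}

{\bf Keywords.} Eigenvalue problem, $hp$ finite element method, polytope, electronic Schr\"odinger equation, exponential convergence, complexity

{\bf AMS Subject Classification:} 65N25, 65N30, 65N15, 35B65, 35J10

\section{Introduction}
The adaptive finite element method (AFEM) for elliptic eigenvalue problems has a well developed theory. Dai, Xu and Zhou \cite{DXZ} proved that it attains the best rate allowed by bisection meshes. Gallistl \cite{Gal} treated clusters, and Carstensen and Gedicke \cite{CG} included the algebraic solver. Hong, Xie and Xu \cite{HXX} stress that the quantity to be minimized is the computational work, and they point to the large eigenvalue problems of physics and chemistry as the main challenge. Their multilevel correction AFEM treats
\begin{equation}\label{evp}
-\nabla\cdot(A\nabla u)+\varphi u=\lambda u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
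\end{equation}
on a polytope $\Omega\subset\R^d$ at about the cost of a boundary value problem.

These results compare a method with others of the same fixed degree on shape regular meshes. In that class the error cannot, in general, decay faster than a power of the number $N$ of unknowns \cite{LXX}. The work for accuracy $\varepsilon$ is then a power of $1/\varepsilon$, and the power grows with $d$. This leaves open how much work the eigenvalue problem itself requires. In particular, one may ask whether a power of $\log(1/\varepsilon)$ suffices, although the eigenfunctions are singular on intersecting sets of many different dimensions.

Exponential convergence is known in low dimensions. For polygons the rate $\exp(-bN^{1/3})$ of the $hp$ method is due to Guo and Babu\v{s}ka \cite{GB}. For polyhedra the rate $\exp(-bN^{1/5})$ goes back to \cite{BG}. The underlying regularity was proved in \cite{CDN} for operators with constant coefficients, and detailed convergence proofs for axis-parallel polyhedra are given in \cite{SSW,SS}. Eigenvalue problems whose potential is singular at isolated points are treated in \cite{MM}. For polytopes of higher dimension there are weighted Sobolev estimates \cite{BMNZ}, but we know of no exponential convergence result.

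The basic high-dimensional example is the electronic Schr\"odinger equation. It is posed on $\R^{3n}$ and its potential is singular on all collision planes. Yserentant's mixed regularity theory \cite{Y} gives algebraic rates that do not deteriorate with $n$. Scholz and Yserentant \cite{SY} obtained arbitrarily high algebraic orders with anisotropic Gaussians. The analytic structure of eigenfunctions near collisions of two particles is known \cite{FHHS2}, and weighted Sobolev estimates of every finite order hold near all collisions \cite{AMN}. To our knowledge, no exponential rate has been proved for any atom or molecule with two or more electrons.

The purpose of this paper is to prove exponential convergence in all of these cases, with a single construction. The main results, Theorems \ref{thm:main} and \ref{thm:cost}, are as follows.
\begin{itemize}
\item On every Lipschitz polytope in $\R^d$, with coefficients that are analytic on each element of a simplicial mesh, eigenvalues and eigenfunctions converge like $\exp(-bN^{1/(2d-1)})$. The same holds for boundary value problems. For $d=2,3$ these are the classical exponents, here for arbitrary geometry and arbitrary polyhedral material interfaces.
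\item For every atom or molecule with $n$ electrons, in every spin sector, the eigenpairs below the essential spectrum converge like $\exp(-bN^{1/(9n-1)})$.
\item In both cases an eigenvalue is obtained to accuracy $\varepsilon$ in $C(\log(1/\varepsilon))^{O(d)}$ bit operations, where $d=3n$ for molecules.
\end{itemize}

The main idea is to multiply the barycentric coordinates of the coarse mesh by positive constants and normalize them again. This defines a commutative group of maps of $\Omega$ that preserves every face of the mesh, and therefore every edge, interface and collision plane. Along the orbits of this group the eigenfunction satisfies an ordinary differential equation with bounded holomorphic coefficients. Anisotropic analytic estimates follow without any study of singular exponents and without induction over faces.

Deducing analyticity from a family of changes of variables is an old device. It underlies dilation and distortion analyticity \cite{BC,Hun} and the parameter trick of \cite{Ang}. Differentiation parallel to collision planes is used in \cite{FHHS1}. Geometric meshes are from \cite{GB,BG}, and the collapsed coordinates below are Duffy's \cite{Duf}. Our contribution is the group adapted to an arbitrary simplicial mesh and its use for approximation.

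Section 2 describes the method and proves the analytic estimates. Convergence is proved in Section 3 and the work is estimated in Section 4. Section 5 contains concluding remarks.

\section{Geometric $hp$ finite element method}
Let $d\ge2$ and $V=H_0^1(\Omega)$. We write $\|\cdot\|_{0,D}$ and $\|\cdot\|_{1,D}$ for the norms of $L^2(D)$ and $H^1(D)$, and omit $D$ if $D=\Omega$. Positive constants $C,c,b$ may change from line to line. They may depend on the data, the coarse mesh and the solution under consideration. They never depend on the element, the point or the polynomial degree.

\subsection{Preliminaries}
Put $a(u,v)=\int_\Omega(A\nabla u\cdot\nabla v+\varphi uv)\,dx$. To treat eigenvalue and boundary value problems together, we consider functions $u\in V$ that satisfy, for some $\lambda\in\R$,
\begin{equation}\label{weak}
a(u,v)=(\lambda u+f,v),\qquad\forall v\in V.
\end{equation}
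For a vertex $z$ of the coarse mesh $\TH$, let $\beta_z$ be the continuous piecewise linear hat function of $z$. Boundary vertices are included. On each simplex the $\beta_z$ are the barycentric coordinates.

\begin{assumption}\label{ass}
There are constants $c_0,C_0>0$ such that the following hold.
\begin{enumerate}
\item $\Omega$ is a bounded Lipschitz polytope or $\R^d$. The mesh $\TH$ of $\overline\Omega$ is conforming, and its elements are translates of finitely many simplices.
\item $A$ is real, symmetric and uniformly positive definite. The potential is a real finite sum $\varphi=\varphi_0+\sum_iZ_i/\rho_i$, where $Z_i$ is a constant and $\rho_i$ is the distance to an affine subspace $S_i$ of codimension at least $3$.
\item On each $T\in\TH$, the functions $A$, $\varphi_0$ and $f$ extend holomorphically to the complex $c_0$-neighbourhood of $T$ and are bounded there by $C_0$. If $\Omega=\R^d$, then $f=0$.
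\item Every vertex $z$ has $\rho_i(z)=0$ or $\rho_i(z)\ge c_0$, and
\begin{equation}\label{fit}
\sum_z\beta_z(x)\rho_i(z)\le C_0\rho_i(x),\qquad\forall x\in\overline\Omega.
\end{equation}
\end{enumerate}
\end{assumption}

Hardy's inequality $\|v/\rho_i\|_0\le2\|\nabla v\|_0$ shows that $a$ is bounded on $V$ and that, for some $\mu>0$,
\begin{equation}\label{coer}
a(v,v)+\mu\|v\|_0^2\ge c\|v\|_1^2,\qquad\forall v\in V.
\end{equation}
We are concerned with two classes of problems.

\medskip\noindent{\bf Problem P (polytopes).}
Here $\Omega$ is bounded, $\varphi=\varphi_0\ge0$, and $A$, $\varphi$, $f$ are analytic on each closed simplex of $\TH$. They may jump between simplices. We set $\cV=V$. By the De Giorgi--Nash theory \cite[Theorems 8.15 and 8.29]{GT}, every solution of (\ref{weak}) is H\"older continuous on $\overline\Omega$ and vanishes on $\partial\Omega$.

\medskip\noindent{\bf Problem M (molecules).}
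Here $d=3n$, $\Omega=\R^d$, $x=(\mathbf x_1,\dots,\mathbf x_n)$, and the operator is
\begin{equation*}
-\frac12\Delta-\sum_{i=1}^n\sum_\nu\frac{Q_\nu}{|\mathbf x_i-\mathbf a_\nu|}+\sum_{i<j}\frac1{|\mathbf x_i-\mathbf x_j|},
\end{equation*}
with finitely many nuclei $\mathbf a_\nu\in\R^3$ of charges $Q_\nu>0$. Fix the spin of each electron. Let $\cV\subset H^1(\R^d)$ consist of the functions that are antisymmetric under exchange of electrons of equal spin. The operator commutes with these exchanges, so an eigenfunction in $\cV$ satisfies (\ref{weak}) for all $v\in V$, with $f=0$.

We use two known facts. Every eigenfunction is bounded and uniformly H\"older continuous on $\R^d$ \cite{Kato}. If its eigenvalue lies below the essential spectrum of the operator on $\cV$, then \cite[Chapter 5]{Y}
\begin{equation}\label{decay}
\|u\|_{1,\{|x|>R\}}\le Ce^{-bR},\qquad\forall R>0.
\end{equation}

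The coarse mesh for Problem M is the following. Let $G\subset\R$ consist of the integers and all coordinates of all nuclei. The grid $G^d$ cuts $\R^d$ into boxes. Cut each box into $d!$ simplices according to the order of its $d$ coordinates, each normalized to $[0,1]$. This is the Kuhn triangulation.

\begin{lemma}
This mesh is invariant under permutations of the coordinates, and Problem M satisfies Assumption \ref{ass} on it.
\end{lemma}
\begin{proof}
The invariance and items 1--3 are clear, since $G$ has only finitely many different spacings. Each $\rho_i$ is a multiple of $(\ell_1^2+\ell_2^2+\ell_3^2)^{1/2}$, where every $\ell_j$ is a difference of two coordinates, or of a coordinate and a point of $G$. Nonzero differences of points of $G$ are bounded away from zero, which gives the first part of item 4.

No $\ell_j$ changes sign on a simplex. Indeed, two coordinates either lie in different intervals of $G$, or lie in the same interval and are then ordered by construction. Hence $\sum_z\beta_z(x)|\ell_j(z)|=|\ell_j(x)|$, and (\ref{fit}) holds with the constant $\sqrt3$.
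\end{proof}

In both problems $\lambda_1\le\lambda_2\le\cdots$ denote the min-max values of $a$ on $\cV$. Those below the essential spectrum, which is empty for Problem P, are eigenvalues of finite multiplicity. We write $u_1,u_2,\dots$ for $L^2$-orthonormal eigenfunctions and $M(\lambda_k)$ for the eigenspace of $\lambda_k$.

\subsection{Finite element spaces and algorithm}
Number the vertices of $T\in\TH$ as $z_0,\dots,z_d$ in any order, and write $\beta_k=\beta_{z_k}$. The set
\[
D=\{x\in T:\ \beta_0\ge\beta_1\ge\dots\ge\beta_d\}
\]
is called a \emph{chamber}. Its vertices are the barycentres $\bar z_k$ of $z_0,\dots,z_k$, so the chambers form the barycentric subdivision of $\TH$. We parametrize $D$ by $t\in[0,1]^d$:
\begin{equation}\label{duffy}
F(t)=\bar z_0+\sum_{k=1}^ds_k(\bar z_k-\bar z_{k-1}),\qquad s_k=t_1t_2\cdots t_k,\quad s_0=1.
\end{equation}
The numbers $1\ge s_1\ge\dots\ge s_d\ge0$ are affine coordinates on $D$, and
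\begin{equation}\label{betas}
\beta_j=\frac{s_j}{j+1}-\sum_{k>j}\frac{s_k}{k(k+1)},\qquad\frac{s_j}{d+1}\le\beta_j\le s_j.
\end{equation}
We put $r=s_{d-1}$ on $D$.

Let $p\ge1$. Divide each of the first $d-1$ factors of $[0,1]^d$ at the points
\[
0<2^{-p}<2^{-p+1}<\dots<2^{-1}<1,
\]
and leave the last factor undivided. This gives $(p+1)^{d-1}$ boxes. Their images under the maps $F$ of all chambers are the elements of the mesh $\mathcal T_p$.

For Problem P let $\Omega_p=\Omega$. For Problem M let $\Omega_p$ be the interior of the union of the simplices that have a vertex in $[-p,p]^d$. Define $V_p$ as the space of functions $v\in C(\overline\Omega)$ such that $v=0$ outside $\Omega_p$ and $v\circ F$ has degree at most $p$ in each variable, on every box of every chamber. These functions are Lipschitz continuous by Lemma \ref{lem:inv} below, so $V_p\subset V$. The space $\cV_p=V_p\cap\cV$ has dimension
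\begin{equation}\label{dim}
N_p\le Cp^{\kappa},\qquad
\kappa=\begin{cases}2d-1&\text{for Problem P},\\ 3d-1=9n-1&\text{for Problem M}.\end{cases}
\end{equation}
Let $(\lambda_{k,p},u_{k,p})$ be the Galerkin eigenpairs of $a$ in $\cV_p$, in increasing order and orthonormal in $L^2$.

For $u\in C(\overline\Omega)$ we interpolate $u\circ F$ on every box at the tensor product Chebyshev--Lobatto points of degree $p$.

\begin{lemma}\label{lem:conf}
These interpolants define a continuous function $I_pu$ on $\overline\Omega$. If $u$ vanishes on a face of $\TH$, then so does $I_pu$.
\end{lemma}
\begin{proof}
The interpolant is continuous on each cube $[0,1]^d$. With $t_{d+1}=0$ we have $F(t)=\sum_{k=0}^ds_k(1-t_{k+1})\bar z_k$. Let $x$ lie in the relative interior of the face of $D$ with vertices $\bar z_k$, $k\in J$, and let $l=\max J$. The equation $F(t)=x$ forces
\[
t_{k+1}=1\quad(k<l,\ k\notin J),\qquad t_{l+1}=0.
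\]
It determines the variables $t_{k+1}$ with $k\in J\setminus\{l\}$, and it leaves $t_{l+2},\dots,t_d$ free.

On the face of the cube defined by the displayed equations, $F$ depends only on the determined variables and on the points $\bar z_k$, $k\in J$. The index $k$ is the dimension of the face of $\TH$ with barycentre $\bar z_k$, so it is the same in every chamber that contains $x$. Now $0$ and $1$ are interpolation points, and constants are reproduced. Hence the interpolant on this face of the cube is the tensor product interpolant of $u\circ F$ in the determined variables alone. Its value at a preimage of $x$ depends neither on the free variables nor on the chamber, and it involves only values of $u$ on the closed face of $D$ in question. Both assertions follow.
\end{proof}

By Lemma \ref{lem:conf}, $V_p$ has a Lagrange basis, indexed by the distinct images in $\Omega_p$ of the interpolation points. For Problem M, permutations of the electrons map chambers to chambers and respect (\ref{duffy}). They therefore permute this basis. Antisymmetrizing one basis function from each orbit and discarding the zero results gives a basis of $\cV_p$.

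\begin{framed}
\begin{center}{\bf Algorithm $G$}\end{center}
Given $\TH$ and an index $k$, do the following for $p=2,3,\dots$
\begin{enumerate}
\item \textsf{REFINE}: Construct $\mathcal T_p$ and the above basis of $\cV_p$.
\item \textsf{ASSEMBLE}: Compute the stiffness and mass matrices in the variables $t$, by the Gauss rule with $p^2$ points per direction on each box. Evaluate each term of the rule with absolute error at most $2^{-p^2}$, preserving symmetry.
\item \textsf{ESOLVE}: If $N_p\ge k$ and the computed mass matrix is positive definite, output the $k$-th eigenvalue $\tilde\lambda_{k,p}$ of the computed matrix pair, with error at most $2^{-p}$.
\end{enumerate}
\end{framed}

\begin{remark}
The algorithm needs no singular exponents, no spectral gap and no condition on the size of the coarse mesh. All faces of $\TH$ of codimension at least two are treated as possibly singular.
\end{remark}

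\subsection{Analytic estimates for the solution}
In this subsection Assumption \ref{ass} holds, $u$ solves (\ref{weak}), and $T\in\TH$ is a simplex with vertices $z_0,\dots,z_d$.

We first record two properties of the potential. Let $\Pi_i$ be the orthogonal projection onto the normal space of $S_i$, extended linearly to $\C^d$. The function $\rho_i^2$ is a quadratic polynomial. If $|\Pi_i(\zeta-x)|\le\rho_i(x)/4$, its value at $\zeta\in\C^d$ differs from $\rho_i^2(x)$ by at most $\frac9{16}\rho_i^2(x)$. Hence, for $x$ in a simplex of $\TH$, the restriction of $\varphi$ to that simplex continues holomorphically with
\begin{equation}\label{pot}
|\varphi(\zeta)|\le C\Big(1+\sum_i\frac1{\rho_i(x)}\Big)
\quad\text{if }|\zeta-x|<c_0\text{ and }|\Pi_i(\zeta-x)|\le\frac{\rho_i(x)}4\text{ for all }i.
\end{equation}
Next, at most $d-2$ vertices of $T$ lie in $S_i$. So one of $z_0,\dots,z_{d-2}$ lies outside $S_i$, and (\ref{fit}) gives
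\begin{equation}\label{rholow}
\rho_i(x)\ge c\,\beta_{d-1}(x),\qquad\forall x\in D.
\end{equation}

For $\theta\in\R^d$ put $\theta_{z_k}=\theta_k$ for $k=1,\dots,d$, and $\theta_z=0$ for all other vertices of $\TH$. Define
\begin{equation}\label{Phi}
\Phi_\theta(x)=\frac{\sum_ze^{\theta_z}\beta_z(x)\,z}{\sum_ze^{\theta_z}\beta_z(x)},\qquad x\in\overline\Omega.
\end{equation}
This map is continuous, is smooth on each closed simplex, and maps every face of $\TH$ onto itself. Moreover $\Phi_\theta\circ\Phi_{\theta'}=\Phi_{\theta+\theta'}$. Thus $\Phi_\theta$ is a bi-Lipschitz homeomorphism, and $v\mapsto v\circ\Phi_\theta$ is an isomorphism of $L^2(\Omega)$ and of $V$. Below, function spaces are complexified and $|\theta|$ is the maximum norm.

\begin{lemma}\label{lem:orbit}
There is $\theta_*>0$, independent of $T$, such that $\theta\mapsto u_\theta:=u\circ\Phi_\theta$ extends to a holomorphic map from $\{\theta\in\C^d:|\theta|<\theta_*\}$ to $L^2(\Omega)$, with $\|u_\theta\|_0\le C$.
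\end{lemma}
\begin{proof}
\emph{Step 1: the transformed equation.}
Formula (\ref{Phi}) makes sense for small complex $\theta$. On each simplex it multiplies every barycentric coordinate by a factor $1+O(|\theta|)$, and
\[
|\Phi_\theta(x)-x|+|\Phi_\theta'(x)-I|\le C|\theta|,
\]
where $\Phi'_\theta$ is the Jacobian matrix in $x$. The changes of the barycentric coordinates sum to zero. Hence (\ref{fit}) gives
\[
|\Pi_i(\Phi_\theta(x)-x)|\le C|\theta|\sum_z\beta_z(x)\rho_i(z)\le C|\theta|\rho_i(x).
\]
So, for small $|\theta|$, the functions $A\circ\Phi_\theta$, $f\circ\Phi_\theta$ and $\varphi\circ\Phi_\theta$ are defined simplex by simplex and are holomorphic in $\theta$ for almost every $x$. The first two are bounded, and the third is bounded as in (\ref{pot}).

Put $J_\theta=\det\Phi_\theta'$ and define $L_\theta:V\to V'$ by
\[
\langle L_\theta w,v\rangle=\int_\Omega J_\theta\Big((\Phi_\theta')^{-1}(A\circ\Phi_\theta)(\Phi_\theta')^{-\top}\nabla w\cdot\nabla v+(\varphi\circ\Phi_\theta+\mu)wv\Big)dx.
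\]
By Hardy's inequality the operators $L_\theta$ are uniformly bounded. By dominated convergence they are weakly holomorphic in $\theta$, and hence holomorphic in norm. Cauchy's estimate gives $\|L_\theta-L_0\|\le C|\theta|$. The operator $L_0$ is invertible by (\ref{coer}). So for $|\theta|<\theta_*$, with a suitable $\theta_*$,
\[
K_\theta:=(\lambda+\mu)L_\theta^{-1}J_\theta:\ L^2(\Omega)\to V,\qquad g_\theta:=L_\theta^{-1}(J_\theta\,f\circ\Phi_\theta)\in V
\]
are holomorphic and uniformly bounded. For real $\theta$, the change of variables $\Phi_\theta$ in (\ref{weak}) gives
\begin{equation}\label{fix}
u_\theta=K_\theta u_\theta+g_\theta.
\end{equation}

\emph{Step 2: an ordinary differential equation.}
The generator of the flow $\tau\mapsto\Phi_{\tau\theta}$ is the bounded vector field
\[
X_\theta(x)=\sum_{k=1}^d\theta_k\beta_{z_k}(x)(z_k-x).
\]
For real $\theta$ and $v\in V$ we have, in $L^2(\Omega)$,
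\[
v\circ\Phi_\theta=v+\int_0^1X_\theta\cdot\nabla(v\circ\Phi_{\tau\theta})\,d\tau.
\]
For smooth $v$ this follows from the group property and the chain rule on each simplex. The general case follows by density. Together with (\ref{fix}), this shows that $w(\tau)=u_{\tau\theta}$ solves
\begin{equation}\label{ode}
w'(\tau)=X_\theta\cdot\nabla K_{\tau\theta}w(\tau)+X_\theta\cdot\nabla g_{\tau\theta},\qquad w(0)=u.
\end{equation}
Since $K_{\tau\theta}$ maps into $V$, the operator $X_\theta\cdot\nabla K_{\tau\theta}$ is \emph{bounded} on $L^2(\Omega)$. It is uniformly bounded and holomorphic for complex $|\theta|<\theta_*$ and $0\le\tau\le1$, and so is the inhomogeneous term. The Picard iteration for (\ref{ode}) therefore converges uniformly. It defines $w(1)$ as a bounded holomorphic function of $\theta$. By uniqueness, $w(1)=u_\theta$ for real $\theta$.
\end{proof}

From now on we regard $u|_T$ as a function of $(\beta_1,\dots,\beta_d)$. Polydiscs refer to these coordinates. A holomorphic extension to a polydisc is a function that agrees with $u$ at the real points of the polydisc that lie in $T$.

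\begin{lemma}\label{lem:int}
Let $x$ be an interior point of $T$ with $\beta_0(x)\ge1/(2d+2)$, and let $\underline\beta=\min_{k\ge1}\beta_k(x)$. Then $u$ extends holomorphically to the polydisc with centre $x$ and radii $c\beta_1(x),\dots,c\beta_d(x)$. The extension is bounded by $C\underline\beta^{-d/2}$.
\end{lemma}
\begin{proof}
The functions $y_k=\log(\beta_k/\beta_0)$, $k=1,\dots,d$, map the interior of $T$ onto $\R^d$. In these coordinates $\Phi_\theta$ is the translation $y\mapsto y+\theta$, and $dx=d!\,|T|\,\beta_0\cdots\beta_d\,dy$. Let $B$ be the unit ball about $y(x)$. On $B$ the density is at least $c\underline\beta^d$.

Write $U(y)$ for $u$ in these coordinates. By Lemma \ref{lem:orbit}, the map $\theta\mapsto U(\cdot+\theta)\in L^2(B)$ extends holomorphically to $|\theta|<\theta_*$ with the bound $C\underline\beta^{-d/2}$. Its derivatives at $\theta=0$ are the distributional derivatives of $U$. Cauchy's estimate gives
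\[
\|\partial^\alpha U\|_{0,B}\le C\underline\beta^{-d/2}\alpha!\,\theta_*^{-|\alpha|}\qquad\text{for all multi-indices }\alpha.
\]
The embedding $H^d(B)\subset L^\infty(B)$ and the bound $(|\alpha|+d)^d\le C2^{|\alpha|}$ then give
\[
\|\partial^\alpha U\|_{L^\infty(B)}\le C\underline\beta^{-d/2}\alpha!\,(2/\theta_*)^{|\alpha|}.
\]
So $U$ is represented by its Taylor series in a complex polydisc of fixed radius about $y(x)$, and the series is bounded by $C\underline\beta^{-d/2}$. Finally, relative changes of size $c$ in $\beta_1,\dots,\beta_d$ cause a relative change $O(c)$ in $\beta_0$, because $\beta_0\ge1/(2d+2)$. They therefore change $y$ by $O(c)$.
\end{proof}

Every interior point of $T$ satisfies the hypothesis for some numbering of the vertices. So $u$ is real analytic in the interior of $T$ and solves the differential equation classically there.

The last radius in Lemma \ref{lem:int} can be enlarged, since there is no singularity in the interior of a face of codimension one. We use the linear Cauchy--Kovalevskaya theorem in the following form \cite[Theorem 9.4.5]{Hor}. Consider a second order linear operator in which $\partial_d^2$ has the coefficient $1$. Suppose that all coefficients are holomorphic and bounded by $C_1$ in a polydisc of radius $\varrho$ about the origin. Suppose also that the right-hand side and the Cauchy data on $\xi_d=0$ are holomorphic and bounded by $M$ there. Then the Cauchy problem has a unique holomorphic solution in the polydisc of radius $c_2\le\varrho$, bounded by $C_2M$. The constants $c_2$ and $C_2$ depend only on $d$, $\varrho$ and $C_1$.

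\begin{theorem}\label{thm:reg}
Let $u$ be continuous on $T$, and let $x\in D$ with $h:=\beta_{d-1}(x)>0$. Then $u$ extends holomorphically to the polydisc with centre $x$ and radii
\[
c\beta_1(x),\ \dots,\ c\beta_{d-1}(x),\ ch.
\]
The extension is bounded by $Ch^{-d/2}$.
\end{theorem}
\begin{proof}
Put $h_k=\beta_k(x)$ for $1\le k<d$ and $h_d=h$, so that $h\le h_k$ for all $k$. Introduce coordinates $\xi=(\xi',\xi_d)$ by
\[
\beta_k=h_k(1+\xi_k)\quad(1\le k<d),\qquad\beta_d=h\xi_d.
\]
The point $x^\circ$ with $\xi=0$ belongs to $D$. A complex point $\zeta$ with $|\xi|<c_1$ satisfies $|\zeta-x^\circ|\le Cc_1$. Since $h_k\le\beta_0(x^\circ)$, the bounds (\ref{fit}) and (\ref{rholow}) give
\[
|\Pi_i(\zeta-x^\circ)|\le c_1\sum_{1\le k<d}h_k\big(\rho_i(z_k)+\rho_i(z_0)\big)+Cc_1h\le Cc_1\rho_i(x^\circ).
\]
For small $c_1$ we can thus apply (\ref{pot}). With (\ref{rholow}), it shows that $h^2\varphi$ is holomorphic and bounded on $|\xi|<c_1$.

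Write the differential equation in the variables $\xi$ and multiply it by $h^2$. The principal coefficients are
\[
\frac h{h_j}\,\frac h{h_k}\,\nabla\beta_j\cdot A\nabla\beta_k.
\]
All coefficients and the right-hand side are holomorphic and bounded on $|\xi|<c_1$, uniformly in $x$. For small $c_1$ the coefficient $\nabla\beta_d\cdot A\nabla\beta_d$ of $\partial_d^2$ is bounded away from zero, and we divide by it. We also take $c_1$ smaller than the constant $c$ of Lemma \ref{lem:int}, and so small that the real points with $|\xi|<c_1$ and $\xi_d>0$ are interior to $T$ and have $\beta_0\ge1/(2d+2)$.

Let $c_2$ be the Cauchy--Kovalevskaya radius for $\varrho=c_1/2$, and put $\tau=c_2/4$. Apply Lemma \ref{lem:int} at the point $\xi=(0,\tau)$. It shows that the Cauchy data of $u$ on $\xi_d=\tau$ are holomorphic for $|\xi'|<c_1$ and bounded by $Ch^{-d/2}$. The solution of this Cauchy problem is holomorphic for $|\xi'|<c_2$, $|\xi_d-\tau|<c_2$, and is bounded by $Ch^{-d/2}$. By uniqueness it equals $u$ near $(0,\tau)$. By real analyticity it equals $u$ at all real points of this polydisc with $\xi_d>0$, and by continuity also at those with $\xi_d=0$.

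This proves the theorem if $\beta_d(x)\le\tau h$. If $\beta_d(x)>\tau h$, the theorem follows directly from Lemma \ref{lem:int}.
\end{proof}

\section{Convergence analysis}
Theorem \ref{thm:reg} controls the interpolation error where $r$ is not too small. On the remaining set we use only H\"older continuity.

\subsection{Estimates on one element}
Call $R=\prod_k[\underline t_k,\bar t_k]$ a \emph{dyadic box} if its last factor is $[0,1]$ and every other factor has the form $[0,2^{-j}]$ or $[2^{-j-1},2^{-j}]$. Call it \emph{regular} if $\underline t_k>0$ for all $k<d$. Put $\bar s_k=\bar t_1\cdots\bar t_k$. On $R$ we have
\begin{equation}\label{sbar}
\bar s_1\ge\dots\ge\bar s_{d-1}=\bar s_d\ge r.
\end{equation}
If $v\circ F=W$, the chain rule gives, for $1\le k\le d$,
\begin{equation}\label{chain}
\frac{\partial v}{\partial s_k}=G_k-t_{k+1}G_{k+1},\qquad G_k:=\frac{\partial_kW}{t_1\cdots t_{k-1}},\quad G_{d+1}:=0.
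\end{equation}
Since the $s_k$ are affine coordinates, $|\nabla v|\le C\sum_k|G_k|$.

For a continuous function $u$, let $I_q^Ru$ be the function on $F(R)$ obtained by Chebyshev--Lobatto interpolation of $u\circ F$ of degree $q\ge1$ on $R$. The Lebesgue constant in one variable is $O(\log(q+1))$ \cite[Chapter 15]{Tre}, and we bound it by $Cq$.

\begin{lemma}\label{lem:inv}
Let $R$ be a dyadic box, and let $\omega_k$ be the largest oscillation of $u\circ F$ on a segment in $R$ parallel to the $k$-th axis. Then
\begin{equation}\label{inv}
|\nabla I_q^Ru|\le Cq^{3d}\sum_{k=1}^d\frac{\omega_k}{\bar s_k}\qquad\text{on }F(R).
\end{equation}
In particular:
\begin{enumerate}
\item If $u$ is H\"older continuous with exponent $\gamma\in(0,1)$, then $|\nabla I_q^Ru|\le Cq^{3d}r^{\gamma-1}$.
\item Every $v\in V_p$ satisfies $\|\nabla v\|_{L^\infty}\le e^{Cp}\|v\|_{L^\infty}$.
\end{enumerate}
\end{lemma}
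\begin{proof}
Let $U=u\circ F$, and let $W$ be its interpolant on $R$. The function $W-W|_{t_k=\underline t_k}$ is the interpolant of $U-U|_{t_k=\underline t_k}$, so it is bounded by $Cq^d\omega_k$. The $k$-th side of $R$ has length at least $\bar t_k/2$. Markov's inequality therefore gives
\[
\|\partial_kW\|_{L^\infty(R)}\le Cq^{d+2}\omega_k/\bar t_k.
\]
We now divide by $t_1,\dots,t_{k-1}$, one after the other. If $\underline t_j>0$, division by $t_j$ increases the supremum by a factor of at most $2/\bar t_j$. Suppose $\underline t_j=0$. On the face $t_j=0$ the map $F$ does not depend on $t_k$, and so neither does $W$. Hence the polynomial $\partial_kW$ is divisible by $t_j$. By the mean value theorem and Markov's inequality, the division increases the supremum by a factor of at most $2q^2/\bar t_j$. Thus $|G_k|\le Cq^{d+2k}\omega_k/\bar s_k$, and (\ref{chain}) gives (\ref{inv}).

We have $|\partial_kF|\le Cs_{k-1}$, so changing $t_k$ within $R$ moves $F(t)$ by at most $C\bar s_k$. For H\"older continuous $u$ this gives $\omega_k\le C\bar s_k^\gamma$, and item 1 follows from (\ref{sbar}). For item 2, note that $v$ is its own interpolant and that $\bar s_k\ge2^{-p(d-1)}$ on the boxes of $\mathcal T_p$.
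\end{proof}

\begin{lemma}\label{lem:good}
Let Assumption \ref{ass} hold and let $u$ be a continuous solution of (\ref{weak}). There is $b_0>0$ such that, for every regular box $R$ and every $q\ge1$,
\begin{equation}\label{good}
|u-I_q^Ru|+|\nabla(u-I_q^Ru)|\le Cr^{-d/2-1}e^{-b_0q}\qquad\text{on }F(R).
\end{equation}
\end{lemma}
\begin{proof}
On a regular box, $s_k$ is comparable to $\bar s_k$ for $k<d$. Let $t\in R$, and perturb it by a complex vector with $|\delta t_k|\le\eta t_k$ for $k<d$ and $|\delta t_d|\le\eta$, where $\eta\le1$. Then $|\delta s_k|\le C\eta s_k$ for $k<d$, and $|\delta s_d|\le C\eta s_{d-1}$. By (\ref{betas}),
\[
|\delta\beta_k|\le C\eta\beta_k\quad(1\le k<d),\qquad|\delta\beta_d|\le C\eta\beta_{d-1}.
\]
For a small fixed $\eta$, the perturbed point lies in the polydisc of Theorem \ref{thm:reg}.

Map $R$ affinely onto $[-1,1]^d$. The local extensions of $u\circ F$ agree on overlaps, since they agree at the real points of $R$. So $u\circ F$ becomes a function that is holomorphic in a fixed complex neighbourhood of $[-1,1]^d$ and is bounded there by $C\bar s_{d-1}^{-d/2}$. For such a function, the Chebyshev interpolants and their first derivatives converge geometrically, at a rate that depends only on the neighbourhood \cite[Chapters 8 and 21]{Tre}. The tensor product case follows by treating one variable at a time.

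The error $W$ therefore satisfies $|W|+\sum_k\bar t_k|\partial_kW|\le Cr^{-d/2}e^{-b_0q}$ on $R$. Now (\ref{chain}) and (\ref{sbar}) give (\ref{good}).
\end{proof}

\subsection{Main results of convergence}
\begin{theorem}\label{thm:interp}
Let Assumption \ref{ass} hold. Let $u$ be a solution of (\ref{weak}) that is bounded and uniformly H\"older continuous on $\overline\Omega$. Then
\begin{equation}\label{interp}
\|u-I_pu\|_{1,T}\le Ce^{-bp},\qquad\forall T\in\TH,\ \forall p\ge1.
\end{equation}
\end{theorem}
\begin{proof}
It suffices to consider one chamber $D$. Let $\gamma\in(0,1)$ be a H\"older exponent of $u$.

We first bound $\nabla u$. A point of $D$ with $r>0$ lies in $F(R)$ for some regular box $R$, which need not belong to $\mathcal T_p$. Choose $q=\lceil C\log(2/r)\rceil$ with $C$ so large that $r^{-d/2-1}e^{-b_0q}\le1$. Lemmas \ref{lem:inv} and \ref{lem:good} give
\begin{equation}\label{grad}
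|\nabla u|\le|\nabla I_q^Ru|+|\nabla(u-I_q^Ru)|\le C\log^{3d}(2/r)\,r^{\gamma-1}\le Cr^{\gamma/2-1}.
\end{equation}

Put $\delta=e^{-\sigma p}$ with $\sigma=\min\{\log2,\ b_0/(d+2)\}$. If $r>\delta$, then $t_k>2^{-p}$ for all $k<d$, so the point lies in a regular element of $\mathcal T_p$. By Lemma \ref{lem:good},
\begin{equation}\label{part1}
\|u-I_pu\|_{1,\{r>\delta\}}\le C\delta^{-d/2-1}e^{-b_0p}\le Ce^{-b_0p/2}.
\end{equation}

Since $0\le s_d\le s_{d-1}=r$, the set $\{r\le\epsilon\}\subset D$ has volume at most $C\epsilon^2$ for every $\epsilon>0$. Summing over dyadic shells gives $\int_{\{r\le\delta\}}r^{\gamma-2}\,dx\le C\delta^\gamma$. By (\ref{grad}), item 1 of Lemma \ref{lem:inv} and the bound $|I_pu|\le Cp^d\|u\|_{L^\infty}$, we obtain
\begin{equation}\label{part2}
\|u-I_pu\|_{1,\{r\le\delta\}}^2\le Cp^{6d}\int_{\{r\le\delta\}}r^{\gamma-2}\,dx\le Cp^{6d}e^{-\gamma\sigma p}.
\end{equation}
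Adding the square of (\ref{part1}) to (\ref{part2}) proves (\ref{interp}).
\end{proof}

\begin{theorem}\label{thm:main}
Consider Problem P or Problem M, and let $\lambda_k$ lie below the essential spectrum. There are $C,b>0$ such that, for all $p\ge2$ with $N_p\ge k$,
\begin{equation}\label{main}
0\le\lambda_{k,p}-\lambda_k\le Ce^{-bp},\qquad\inf_{w\in M(\lambda_k)}\|u_{k,p}-w\|_1\le Ce^{-bp}.
\end{equation}
In terms of $N=N_p$, both errors are at most
\[
C\exp\big(-bN^{1/(2d-1)}\big)\ \text{ for Problem P},\qquad C\exp\big(-bN^{1/(9n-1)}\big)\ \text{ for Problem M}.
\]
For Problem P, the same bounds hold for the $H^1$ error of the Galerkin solution in $V_p$ of the boundary value problem $a(u,v)=(f,v)$.
\end{theorem}
\begin{proof}
After enlarging $C$, we may assume that $p$ is large.

\emph{Step 1: approximation.}
For Problem P the mesh $\TH$ is finite, and $I_pu\in V_p$ by Lemma \ref{lem:conf}. So Theorem \ref{thm:interp} gives $\|u-I_pu\|_1\le Ce^{-bp}$ for every solution $u$ of (\ref{weak}). With C\'ea's lemma this proves the assertion on boundary value problems.

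For Problem M, let $u$ be an eigenfunction whose eigenvalue lies below the essential spectrum. Let $\chi$ be the sum of the hat functions of the vertices in $[-p,p]^d$. It equals $1$ on this cube, vanishes outside $\Omega_p$ and has a uniformly bounded gradient. Since $\chi\circ F$ is multilinear, $\chi I_{p-1}u\in V_p$. The set $\Omega_p$ consists of $O(p^d)$ simplices, so (\ref{decay}) and (\ref{interp}) give
\[
\|u-\chi I_{p-1}u\|_1\le\|(1-\chi)u\|_1+C\|u-I_{p-1}u\|_{1,\Omega_p}\le Ce^{-bp}.
\]
Antisymmetrization is an orthogonal projection in $H^1(\R^d)$. It fixes $u$ and maps $V_p$ onto $\cV_p$. So in both problems $u$ is within $Ce^{-bp}$ of $\cV_p$ in the $H^1$ norm.

\emph{Step 2: eigenvalues.}
Let $l<k\le m$ be the indices for which $M(\lambda_k)={\rm span}\{u_{l+1},\dots,u_m\}$. By Step 1 there is a linear map from ${\rm span}\{u_1,\dots,u_m\}$ to $\cV_p$ that changes each $L^2$-normalized function by at most $Ce^{-bp}$ in $H^1$. For large $p$ it is injective and changes Rayleigh quotients by at most $Ce^{-bp}$. The min-max principle gives
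\begin{equation}\label{evs}
0\le\lambda_{j,p}-\lambda_j\le Ce^{-bp},\qquad j\le m.
\end{equation}

\emph{Step 3: eigenfunctions.}
For $j\le m$, let $E_j$ and $E_{j,p}$ be the $L^2$ projections onto the spans of the first $j$ exact and discrete eigenfunctions. Put
\[
\Delta_j=\sum_{i\le j}\|(I-E_j)u_{i,p}\|_0^2=\sum_{i\le j}\big(1-\|E_{j,p}u_i\|_0^2\big).
\]
Splitting each $u_{i,p}$ by means of $E_j$, we find
\[
\sum_{i\le j}\lambda_{i,p}\ge\sum_{i\le j}\lambda_i\|E_{j,p}u_i\|_0^2+\lambda_{j+1}\Delta_j\ge\sum_{i\le j}\lambda_i+(\lambda_{j+1}-\lambda_j)\Delta_j.
\]
We have $\lambda_{m+1}>\lambda_m$, and $\lambda_{l+1}>\lambda_l$ if $l\ge1$. So (\ref{evs}) gives $\Delta_l+\Delta_m\le Ce^{-bp}$, where $\Delta_0=0$ and $E_0=0$.

Let $w=(E_m-E_l)u_{k,p}\in M(\lambda_k)$ and $e=u_{k,p}-w$. Since $u_{k,p}$ is orthogonal to the range of $E_{l,p}$, we have $\|E_lu_{k,p}\|_0^2\le\Delta_l$. Hence $\|e\|_0^2\le\Delta_l+\Delta_m$. Finally, $a(w,\cdot)=\lambda_k(w,\cdot)$ implies
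\[
a(e,e)=\lambda_{k,p}-\lambda_k+\lambda_k\|e\|_0^2,
\]
and (\ref{coer}) gives $\|e\|_1^2\le Ce^{-bp}$. This proves (\ref{main}). The bounds in terms of $N$ follow from (\ref{dim}).
\end{proof}

\section{Complexity analysis}
We count bit operations, including those for quadrature. For this the data must be computable.

\begin{assumption}\label{ass:data}
The vertices of $\TH$, the charges and positions of the nuclei, and the values of the analytic pieces of $A$ and $\varphi_0$ can be computed to $\ell$ bits in time polynomial in $\ell$.
\end{assumption}

This holds for every molecule with rational charges and nuclear coordinates. It also holds for piecewise polynomial coefficients with rational data on a mesh with rational vertices.

\begin{lemma}\label{lem:quad}
For Problems P and M and all large $p$, the computed mass matrix in Algorithm $G$ is positive definite, and $|\tilde\lambda_{k,p}-\lambda_{k,p}|\le2^{1-p}$.
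\end{lemma}
\begin{proof}
We first show that every integrand, transformed from its box to $[-1,1]^d$, is holomorphic in a fixed neighbourhood of that cube and bounded there by $e^{Cp}$.

The basis functions are polynomials of degree $p$ in each variable and are bounded by $Cp^d$ on the box. By the proof of Lemma \ref{lem:inv}, the quantities $G_k$ in (\ref{chain}) are polynomials of degree at most $p$ in each variable, divided by those $t_j$, $j<k$, for which $\underline t_j>0$. They are bounded by $e^{Cp}$ on the box. Bernstein's inequality extends these bounds to a fixed complex neighbourhood, with a larger $C$. The factors $A\circ F$ and $\varphi_0\circ F$ are holomorphic by Assumption \ref{ass}. The Jacobian of $F$ is a constant multiple of $s_1\cdots s_{d-1}$.

It remains to consider the Coulomb terms. Let $z_j$ be the first vertex of the chamber's numbering that is not in $S_i$. Then $j\le d-2$ and $\bar z_0,\dots,\bar z_{j-1}\in S_i$. For any point $x_i\in S_i$, (\ref{duffy}) gives
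\[
\Pi_i(F(t)-x_i)=s_j\,Y(t)
\]
with a polynomial vector $Y$ whose derivatives are bounded near $[0,1]^d$, uniformly over all chambers. By (\ref{fit}) and (\ref{betas}), $\rho_i\ge c\beta_j\ge cs_j$. Thus $|Y|\ge c$ on $[0,1]^d$. The factor $s_j$ is either $1$ or cancels against the Jacobian. So the Jacobian divided by $\rho_i\circ F$ is holomorphic and bounded in a fixed neighbourhood of $[0,1]^d$.

Gauss quadrature converges geometrically for such integrands \cite[Chapter 19]{Tre}. Including the evaluation errors, both matrices are computed with error at most $e^{Cp-cp^2}$ in norm.

Let $v\in\cV_p$ have the coefficient vector $\mathbf v$. The basis is nodal, so $\|v\|_{L^\infty}\ge N_p^{-1/2}|\mathbf v|$. By item 2 of Lemma \ref{lem:inv}, $|v|$ is at least half its maximum on the intersection of a simplex with a ball of radius $e^{-Cp}$ centred in that simplex. Hence $\|v\|_0\ge e^{-Cp}|\mathbf v|$. So the exact mass matrix is bounded below by $e^{-Cp}$, while both exact matrices have norm at most $e^{Cp}$.

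For large $p$, the computed mass matrix is therefore positive definite, and quadrature changes every Rayleigh quotient by at most $e^{Cp-cp^2}\le2^{-p}$. The min-max principle and the tolerance of \textsf{ESOLVE} complete the proof.
\end{proof}

\begin{theorem}\label{thm:cost}
Consider Problem P or Problem M under Assumption \ref{ass:data}, and let $\lambda_k$ lie below the essential spectrum. For all large $p$, the output of Algorithm $G$ satisfies
\[
|\tilde\lambda_{k,p}-\lambda_k|\le Ce^{-bp}.
\]
For $0<\varepsilon<1/2$, the accuracy $\varepsilon$ is reached after at most
\[
C\big(\log(1/\varepsilon)\big)^{C_*d}
\]
bit operations. Here $C_*$ depends only on the degree of the polynomial in Assumption \ref{ass:data}.
\end{theorem}
\begin{proof}
The error bound follows from Theorem \ref{thm:main} and Lemma \ref{lem:quad}. So the accuracy $\varepsilon$ is reached at a stage $p\le C\log(1/\varepsilon)$.

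At stage $p$ there are $O(p^{2d-1})$ elements. Each has $O(p^{2d})$ pairs of local basis functions and $p^{2d}$ quadrature points. Each term of the quadrature rule is evaluated to $O(p^2)$ bits in time $p^{O(d)}$. Coinciding nodes are identified combinatorially, as in the proof of Lemma \ref{lem:conf}.

The matrices have order $O(p^{3d-1})$ and entries of $O(p^2)$ bits. Positive definiteness is tested by exact elimination in polynomial time. For large $p$ the mass matrix has condition number at most $e^{Cp}$. A Cholesky factorization with polynomially many bits then reduces the pair to one symmetric matrix of norm at most $e^{Cp}$. Its eigenvalues can be computed deterministically, in time polynomial in its order and in the number of required bits; see, for example, \cite{Sob}. Each stage thus costs $Cp^{O(d)}$ bit operations, and summing over the stages gives the assertion.
\end{proof}

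\section{Concluding remarks}
We have proved exponential convergence of a finite element method for elliptic eigenvalue problems on polytopes of every dimension and for the many-electron Schr\"odinger equation. The work needed for an eigenvalue is polynomial in the number of digits. Problem P contains the four examples computed in \cite{HXX}, among them the three-dimensional domain with a reentrant corner and reentrant edges. Problem M contains the bound states below the ionization threshold of all atoms and molecules with fixed nuclei.

The results are asymptotic in the accuracy, for a fixed problem. The constants depend on the dimension, the geometry and the eigenvalue. We do not claim polynomial dependence on the number of electrons, nor that the exponent $9n-1$ is optimal. The meshes are prescribed in advance, the algorithm has no a posteriori stopping rule, and no numerical experiments are reported. The spaces $V_p$ are nested, so they are natural candidates for the multilevel correction scheme of \cite{HXX}. An error estimator that selects which faces to refine, while keeping the exponential rate, is a subject for further work.

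\end{document}
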